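\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumitem,fullpage}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\wX}{\widetilde X}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\Err}{\operatorname{Err}}
\newcommand{\supp}{\operatorname{supp}}

\title{Instanton energy and aspherical four-manifolds with no smooth finite cover}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The aspherical four-manifold of Davis and Januszkiewicz cannot be smoothed because of its Kirby--Siebenmann invariant, an obstruction which disappears in a double cover. We construct a closed aspherical four-manifold none of whose finite covers is even homotopy equivalent to a closed smooth manifold. We also show that the connected sum of a closed oriented hyperbolic four-manifold with two copies of the $E_8$ manifold is never smoothable. Both results follow from a Donaldson-type theorem for the intersection form of the universal cover, which we prove by following the Chern--Simons invariant of an instanton across many collars.
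\end{abstract}

\maketitle

\section{Introduction}

\subsection{Smoothing aspherical four-manifolds}
Davis and Januszkiewicz \cite[\S5a]{DJ} constructed a closed aspherical topological four-manifold with no smooth structure, and hence no triangulation. It is detected by the Kirby--Siebenmann invariant, which vanishes in every cover of even degree. This leaves a basic question.

\begin{question}\label{q}
Does every closed aspherical topological four-manifold have a smoothable finite cover?
\end{question}

In higher dimensions, aspherical manifolds without smooth structures or triangulations were found in \cite{DH,DFL}; see \cite{LR} for their finite covers. In dimension four, recent progress has been on uniqueness: closed aspherical manifolds can carry several smooth structures \cite{DHHRS,Bay}. On existence, we know of no earlier non-smoothable aspherical four-manifold with vanishing Kirby--Siebenmann invariant. The theorems of Donaldson \cite{Don} and Furuta \cite{Fur} constrain the intersection form, but hyperbolization adds a large indefinite summand to that form. The closest results known to us concern periodic ends and cyclic covers \cite{Tau,FHMT}, where no such summand gets in the way.

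We answer Question~\ref{q} in the negative.

\begin{theorem}\label{thm:main}
There is a closed, oriented, aspherical topological four-manifold $M$, with word hyperbolic fundamental group and vanishing Kirby--Siebenmann invariant, such that no finite index subgroup of $\pi_1(M)$ is the fundamental group of a closed aspherical smooth four-manifold. In particular, no finite cover of $M$ can be smoothed or triangulated.
\end{theorem}

The same method applies to hyperbolic manifolds. Call a vector in a definite lattice an \emph{essential root} if it has square $\pm2$ and is not a sum of two vectors of square $\pm1$. Any root in an $E_8$ summand is essential.

\begin{theorem}\label{thm:hyp}
Let $M$ be a closed oriented hyperbolic four-manifold. Let $N$ be a closed, simply connected topological four-manifold whose intersection form is definite and has an essential root. Then $M\#N$ is not homotopy equivalent to a closed smooth manifold.
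\end{theorem}

For example, suppose $N$ has form $E_8\oplus E_8$ and $\chi(M)\ge8$. Then $M\#N$ and all its finite covers have vanishing Kirby--Siebenmann invariant and satisfy the $11/8$ inequality.

Both theorems are cases of one statement. A \emph{hyperbolic homology manifold} is a finite, connected, oriented four-dimensional complex $X$ of hyperbolic simplices which is locally CAT$(-1)$, and whose vertex links are three-manifolds with the homology of $S^3$. It has \emph{small entropy} if balls of radius $T$ in its universal cover have volume at most $Ce^{hT}$ for some $h<4$. Hyperbolic manifolds qualify, with $h=3$.

A \emph{positive resolution} of $X$ is a smooth manifold obtained by replacing the cone neighborhood of each vertex $v$ by a smooth, simply connected, positive definite manifold $N_v$ with the same oriented boundary. We say that a closed four-manifold $Y$ has \emph{universal form} $Q$ if $H_2(\widetilde Y)$ is the orthogonal direct sum of the translates $\gamma Q$, $\gamma\in\pi_1(Y)$, of a unimodular sublattice $Q$. The zero lattice counts as definite of either sign.

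\begin{theorem}\label{thm:general}
Let $X$ be a hyperbolic homology manifold of small entropy, with a positive resolution $Z_+$. Let $Z_-$ be a closed smooth four-manifold with a degree one map to $X$ that is an isomorphism on $\pi_1$. If $Z_-$ has a negative definite universal form $Q$, then neither $Q$ nor any $H_2(N_v)$ has an essential root.
\end{theorem}

\begin{remark}
We do not know whether the entropy hypothesis is needed. Our proof also does not reach non-diagonal lattices without essential roots, since it works below the energy at which instantons can bubble.
\end{remark}

\subsection{The strategy and the Chern--Simons invariant}
Our starting point is the mechanism used by Daemi, Lidman and Miller Eismeier \cite{DLME} to rule out cosmetic surgeries. Along an instanton, the Chern--Simons invariant drops by the energy spent. An instanton with irreducible limits on a simply connected cobordism must spend a definite amount, and they play this strict loss against the boundedness of an invariant of the three-manifold. Related accounting appears in Taubes' theorem on periodic ends \cite{Tau} and in \cite{Dae,NST}.

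We use the idea in the following form. An instanton of bounded energy which crosses many collars is almost flat on one of them. If this forces its Chern--Simons invariant there to be almost zero, then the energy enclosed by that collar is almost an integer. When the total energy is $1/2$, almost none is enclosed.

\subsubsection{A closed manifold}
Take a ball of large radius $R$ in the universal cover of $Z_-$, and another in that of $Z_+$. Reverse the orientation of the second and glue the two together. The boundaries match only after stabilization, so the resulting closed manifold has a large positive definite subspace in its homology. This subspace is supported along the seam, and the rest is negative definite.

We would like to run the argument of Fintushel and Stern \cite{FS}. There an essential root produces a compact one-manifold of instantons with exactly one endpoint. To restore the dimension count, we allow $F_A^+$ to range over a finite-dimensional space of forms near the seam. The new equation behaves well only while the curvature near the seam is small, so we must show that it stays small.

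\subsubsection{The collars}
A point of the seam is separated from the root by many concentric collars. These grow exponentially, so no compactness argument controls their Chern--Simons invariants. However, each collar consists of two mirror-image halves. We identify the bundles over the two halves so that the connections are close in $L^2$. Their Chern--Simons invariants then cancel.

The identification is built by averaging inward from the seam, and this is where $h<4$ enters. The underlying linear estimate is of the kind found by Donnelly--Xavier \cite{DX} and Pansu \cite{Pan}. The use of a degree one map to obtain a Poincar\'e inequality follows Semmes \cite{Sem}.

\section*{Organization}
Section 2 develops the geometry of the universal cover of $X$. Section 3 sets up the closed manifold and the equation, and states the main estimate. Section 4 deduces the theorems from that estimate, which is proved in Section 5. Section 6 constructs the singular space needed for Theorem~\ref{thm:main}.

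\section{Complexes of small entropy}

Let $X$ be a hyperbolic homology manifold of small entropy, and put $\Gamma=\pi_1(X)$. The universal cover $\wX$ is CAT$(-1)$ and its simplices are convex. Fix a vertex $o$, let $r(x)=d(o,x)$, and let $B_R=\{r<R\}$. Let $\varphi_T:\wX\to\wX$ move each point a distance $T$ along the geodesic toward $o$, stopping at $o$. This map is $1$-Lipschitz and properly homotopic to the identity, so it has degree one.

\subsection{Averaging}
Let $\mathcal G$ be the graph whose vertices $\sigma,\tau$ are the four-simplices of $\wX$ and whose edges $\eta$ are the three-simplices. We measure distances between simplices at their barycenters. If $g$ is a function from the vertices to a Euclidean space, $dg(\eta)$ denotes its difference along $\eta$. Since $\Gamma$ is a non-elementary hyperbolic group, it is non-amenable. Thus finitely supported functions satisfy
\begin{equation}\label{eq:nonamenable}
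\|g\|_{\ell^2}\le C\|dg\|_{\ell^2}.
\end{equation}

\begin{lemma}\label{lem:average}
There is a constant $c_0$ with the following property. For every sufficiently large $T$, there are bounded real numbers $m_{\sigma\tau}$, sets of edges $\Sh(\eta)$, and $\theta>0$ such that:
\begin{enumerate}[label=(\alph*)]
\item We have $\sum_\tau m_{\sigma\tau}=1$. If $m_{\sigma\tau}\ne0$, then $d(\sigma,\tau)\le T+c_0$ and $|r(\tau)-r(\sigma)-T|\le c_0$. These inequalities also hold if $\sigma$ is an endpoint of $\eta$ and $\tau$ is an endpoint of an edge in $\Sh(\eta)$.
\item The operator $\mathcal Ag(\sigma)=\sum_\tau m_{\sigma\tau}g(\tau)$ satisfies
\[|d\mathcal Ag(\eta)|^2\le\theta\sum_{\eta'\in\Sh(\eta)}|dg(\eta')|^2.\]
\item Each edge lies in at most $1/(4\theta)$ of the sets $\Sh(\eta)$.
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof, constants are independent of $T$. Make the following choices $\Gamma$-equivariantly. Let $\nu_\sigma$ be a smooth four-form of integral one supported in the interior of $\sigma$. For $\eta=\sigma\tau$, let $\beta_\eta$ be a three-form supported in $\sigma\cup\tau$, away from the two-skeleton, with $d\beta_\eta=\nu_\sigma-\nu_\tau$. Let $\psi_\sigma$ be a Lipschitz partition of unity with $\psi_\sigma$ supported near $\sigma$. Put
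\[m_{\sigma\tau}=\int_{\wX}\psi_\tau\,\varphi_T^*\nu_\sigma,\qquad \hat g=\sum_\tau\psi_\tau g(\tau).\]
There is a constant $c$ such that $|d\hat g(x)|^2$ is at most a fixed multiple of the sum of $|dg|^2$ over the edges within $c$ of $x$. Let $\Sh(\eta)$ consist of the edges within $c$ of $Y_\eta=\varphi_T^{-1}(\supp\beta_\eta)$. Part (a) holds because $\varphi_T$ has degree one and our forms vanish near $o$.

Where $r>T$, the derivative of $\varphi_T$ preserves the unit radial vector. By the CAT$(-1)$ inequality, it contracts vectors tangent to spheres by at least $\sinh(r-T)/\sinh r\le e^{-T}$. Hence $|\varphi_T^*\beta_\eta|\le Ce^{-2T}$ almost everywhere. The set $Y_\eta$ lies in a ball of radius $T+C$, so it has volume at most $Ce^{hT}$. Stokes' theorem for Lipschitz forms on the oriented pseudomanifold $\wX$ gives
\[|d\mathcal Ag(\eta)|^2=\Big|\int d\hat g\wedge\varphi_T^*\beta_\eta\Big|^2\le Ce^{(h-4)T}\int_{Y_\eta}|d\hat g|^2.\]
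This is (b), with $\theta=Ce^{(h-4)T}$. If $\eta'\in\Sh(\eta)$, then $\eta$ is a bounded distance from $\varphi_T(\eta')$. The number of such $\eta$ is therefore bounded independently of $T$, and (c) holds for large $T$.
\end{proof}

Fix one such $T$, with $T>10c_0$. From now on, the word ``bounded'' and the positive constants $c,C$ refer to bounds independent of the radius $R$, which is always taken large.

\subsection{Truncations}\label{sec:trunc}
Replace the cone at each vertex $v$ of $X$ by a smooth, simply connected manifold $W_v$ with the same boundary. Call the result $W$. It is the union of the $W_v$ and one handle of index $4-k$ for each simplex of dimension $k\ge1$. Lift this decomposition, and a metric, to $\widetilde W$. The \emph{location} of a point of $\widetilde W$ is its image under the lift of a collapsing map $W\to X$.

For a non-empty, bounded, open convex set $U\subset\wX$, let $D_U\subset\widetilde W$ be the union of the pieces corresponding to simplices that meet $U$. Put $D=D_{B_R}$. Near any point, $D$ is determined by which of boundedly many pieces are present. We round its corners, and make its metric a product near the boundary, by a rule depending only on this local pattern. Then the geometry of $D$ is bounded.

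\begin{lemma}\label{lem:trunc}
The manifold $D_U$ is simply connected, its boundary is a homology sphere, and $H_2(D_U)=\bigoplus_{v\in U}H_2(W_v)$. Moreover, for each $\ell$ there is an $\ell'$ such that the following hold for all large $R$.
\begin{enumerate}[label=(\alph*)]
\item Points of $D$ located within $\ell$ of each other are joined in $D$ by a path of length at most $\ell'$. Loops in $D$ of length at most $\ell$ bound disks in $D$ of area and diameter at most $\ell'$.
\item Points of $\partial D$ located within $\ell$ of each other are joined in $\partial D$ by a path of length at most $\ell'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take a derived subdivision of $\wX$ in which the new vertex of each simplex meeting $U$ lies in $U$. These vertices span a subcomplex $K\subset U$. The complementary subcomplex $K'$ is the union of the simplices missing $U$. Every other point lies on a unique segment from $K$ to $K'$ within a simplex. By convexity, sliding along these segments deformation retracts $U$ onto $K$, and $\wX\setminus U$ onto $K'$.

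Thus $K$ is contractible. Its regular neighborhood is a contractible homology manifold, so the boundary of that neighborhood is a homology sphere. Replacing the cones in this neighborhood by the $W_v$ gives $D_U$, and the first assertions follow.

A subset of $D$ whose locations have diameter at most $\ell$ lies in $D_U$, where $U$ is the intersection of $B_R$ with a ball of radius $\ell+C$. Up to translation there are only finitely many such $D_U$. This proves (a).

For (b), which is a form of a property studied in \cite{BM}, work in $\wX$ with $U=B_R$. Join the two boundary points, outside the regular neighborhood, to nearby points $p,p'\in K'$. Let $U'$ be an open ball about $p$ of bounded radius $\rho$ containing $p'$. Since $\varphi_{2\rho}$ has degree one, some component of $\varphi_{2\rho}^{-1}(U')$ maps to $U'$ with non-zero degree. That component has bounded diameter, lies outside $B_R$, and contains preimages of both $p$ and $p'$. These preimages are joined to $p$ and $p'$ by radial segments outside $B_R$. So $p$ and $p'$ are joined outside $B_R$ by a path of bounded diameter, which we retract into $K'$.

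Our two boundary points are now joined by a path outside the regular neighborhood and, by (a), by one inside it. The resulting loop bounds a disk of bounded diameter in $\wX$. Make this disk transverse to $\partial D$. Its intersection with $\partial D$ contains an arc joining the two points. Finiteness of local patterns turns the bound on diameter into a bound on length.
\end{proof}

\section{Instantons on a twisted double}

Assume the hypotheses of Theorem~\ref{thm:general}, and suppose that one of the lattices has an essential root.

\subsection{The closed manifold}
We use the following case of Kreck's stable classification \cite[Theorem 2]{Kre}; see also \cite{KPT}. Suppose two closed oriented smooth four-manifolds have maps to $B\Gamma$ which are isomorphisms on $\pi_1$ and send the fundamental classes to the same element. Then they become orientation-preservingly diffeomorphic after connected sums with copies of $\mathbb{CP}^2$ and $\overline{\mathbb{CP}}{}^2$.

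Since $X=B\Gamma$, we obtain $W=Z_+\#P_+\cong Z_-\#P_-$, where $P_\pm$ are such connected sums. Absorbing $P_+$ into one of the $N_v$ presents $W$ as in Section~\ref{sec:trunc}. Let $P\subset\widetilde W$ be a lift of the punctured $P_-$. There are two orthogonal decompositions
\[H_2(\widetilde W)=\bigoplus_{v\in\wX}H_2(W_v)=\bigoplus_{\gamma\in\Gamma}\big(\gamma Q\oplus H_2(\gamma P)\big).\]
By equivariance, each summand of either decomposition lies in the sum of the summands of the other within a bounded distance. Choose a constant $\ell_0$ so that, for $\gamma$ in $\Gamma_R=\{\gamma: r(\gamma o)\le R-\ell_0\}$, the interior of $D$ contains $\gamma P$ and fixed cycles generating $\gamma Q$.

Form $D^+$ from $D$ by replacing each $W_v$ with $N_v$. Form $D^-$ from $D$ by replacing $\gamma P$ with a ball for each $\gamma\in\Gamma_R$. There are smooth degree one collapsing maps $c_\pm:D\to D^\pm$, with bounded derivative, equal to the identity near the boundary. Set
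\[Z=D^-\cup_{\partial D}(-D^+).\]
This is a closed, simply connected manifold of bounded geometry. Its points have locations in $\wX$, defined up to bounded error. Lemma~\ref{lem:trunc}(a) also holds for $D^-$: push paths and loops off the new balls, fill them in $D$, and apply $c_-$.

Let $\Lambda\subset H_2(D)$ be the orthogonal complement of $\bigoplus_{\gamma\in\Gamma_R}(\gamma Q\oplus H_2(\gamma P))$. Then
\[H_2(Z)=\Lambda_0\oplus\Lambda,\qquad \Lambda_0=\bigoplus_{\gamma\in\Gamma_R}\gamma Q\ \oplus\bigoplus_{v\in B_R}H_2(-N_v).\]
The lattice $\Lambda_0$ is negative definite. Fix an essential root $e$ in one of its summands near $o$, independent of $R$. It is still essential in $\Lambda_0$, because a vector of square $-1$ lies in a single summand.

Choose bases $x_\alpha$ of the groups $H_2(W_v)$ equivariantly. Let $J$ be the inverse of their intersection matrix; it has one block for each $v\in B_R$. Let $y_\alpha$ be the orthogonal projection of $x_\alpha$ to $\Lambda$. This is an integral class, equal to $x_\alpha$ minus a bounded combination of nearby classes. It vanishes unless $v$ is within a bounded distance of $\partial B_R$, and we discard all other blocks.

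Projecting the expansion of $y\in\Lambda$ in the basis $x_\alpha$ gives $y=\sum y_\alpha J_{\alpha\beta}(y_\beta\cdot y)$. So the $y_\alpha$ span $\Lambda$, and the matrix $G=(y_\alpha\cdot y_\beta)$ satisfies
\begin{equation}\label{eq:GJG}
GJG=G.
\end{equation}
The matrix $G$ has exactly $b^+=b^+(Z)$ positive eigenvalues.

For each $\alpha$ choose a point $z_\alpha\in D^-$ near $v$, using one point for the whole block. Represent the dual of $y_\alpha$ by a closed two-form $\omega_\alpha$ supported in the interior of $D^-$, within a bounded distance of $z_\alpha$. This is possible because $y_\alpha$ is orthogonal to the summands that were removed. There are finitely many local patterns, so we may take the $\omega_\alpha$ bounded in $C^1$.

\subsection{Two local estimates}
The first estimate is the usual trivialization of an almost flat bundle; compare \cite[\S4]{Gro}.

\begin{lemma}\label{lem:spread}
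For each $\rho$ there are $\rho'$ and $C$ with the following property. Let $z$ be a point of $D$ or $D^-$. Let $A$ be a metric connection on a Euclidean bundle of rank at most four over the ball of radius $\rho'$ about $z$, and put $\delta=\sup|F_A|$. Then there is a linear map $S_A$ from the fiber at $z$ to $C^1$ sections over the ball of radius $\rho$ such that:
\begin{enumerate}[label=(\alph*)]
\item $S_A$ is gauge equivariant, depends smoothly on $A\in C^1$, and reproduces parallel sections;
\item $|\nabla_AS_A\xi|\le C\delta|\xi|$, and $S_A\xi$ is within $C\delta|\xi|$ of the parallel transport of $\xi$ along any path of length at most $\rho$.
\end{enumerate}
If $\delta$ is small, there is an orthonormal trivialization over the smaller ball with connection form bounded by $C\delta$.
\end{lemma}

\begin{proof}
Cover the smaller ball by boundedly many coordinate balls. Transport $\xi$ to the center of each along a fixed path, and then radially. The covariant derivative of the resulting section is an integral of curvature, so it is $O(\delta|\xi|)$. By Lemma~\ref{lem:trunc}(a), the holonomy around any loop of bounded length is $1+O(\delta)$. So these sections agree on overlaps up to $O(\delta|\xi|)$, and we combine them with a partition of unity. For the last claim, apply $S_A$ to a basis and orthonormalize.
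\end{proof}

\begin{lemma}\label{lem:reg}
Let $A$ be an $SO(3)$-connection on a unit ball $B\subset Z$. Then at the center of $B$,
\[\min(1,|F_A|)\le C\Big(\|F_A\|_{L^2(B)}+\sup_B\big(|F_A^+|+|\nabla_AF_A^+|\big)\Big).\]
\end{lemma}

\begin{proof}
We may assume that the right side is small. Uhlenbeck's theorem \cite{Uhl} gives a Coulomb gauge $a$ on a ball of definite size with $\|a\|_{W^{1,2}}\le C\|F_A\|_{L^2}$. Bootstrap the equations $d^*a=0$ and $d^+a=F_A^+-(a\wedge a)^+$ on shrinking balls, as in \cite[Theorem 2.3.8]{DK}. This gives linear bounds in $W^{1,3}$, $W^{1,6}$ and finally $W^{2,6}\subset C^1$.
\end{proof}

\subsection{The equation}
Let $L\to Z$ be the complex line bundle dual to $e$. It is trivial outside a set of bounded size located near $o$, which we call the \emph{core}. Let $E=\R\oplus L$, identified with its own adjoint bundle, and let $u$ be the unit section of $\R$. Write
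\[q(A)=-\langle F_A\wedge F_A\rangle=\big(|F_A^-|^2-|F_A^+|^2\big)\mathrm{vol}.\]
We normalize the inner product so that $\int_Zq(A)=-p_1(E)/4=1/2$. With this normalization, $q$ integrates to an integer for $SU(2)$-bundles over closed manifolds. Connections have class $W^{2,6}$ and gauge transformations have class $W^{3,6}$.

Let $S_A^\alpha$ be the operator of Lemma~\ref{lem:spread} at $z_\alpha$, on a ball containing $\supp\omega_\alpha$. For $\xi\in\Xi=\bigoplus_\alpha E_{z_\alpha}$, put
\[\Omega_A(\xi)=\sum_\alpha(S_A^\alpha\xi_\alpha)\,\omega_\alpha,\qquad \langle G_A\xi,\xi'\rangle=\int_Z\langle\Omega_A(\xi)\wedge\Omega_A(\xi')\rangle.\]
Fix a large constant $\ell\ge1$. Let $V_\alpha\subset V_\alpha'$ be the balls of radii $\ell$ and $3\ell$ about $z_\alpha$ in $Z$, and put $\cV=\bigcup V'_\alpha$. We take $\ell$ so large that $V_\alpha$ contains $\supp\omega_\alpha$, the ball needed for $S_A^\alpha$, and the disks used in the next proof.

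\begin{lemma}\label{lem:gap}
There is a constant $\lambda>0$ such that the positive eigenvalues of $G$ exceed $3\lambda$. If $\epsilon$ is small and $\sup_\cV|F_A|\le\epsilon$, then $G_A$ has no eigenvalue in $[\lambda,3\lambda]$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:spread}, the $(\alpha,\beta)$ block of $G_A$ is $G_{\alpha\beta}$ times parallel transport from $z_\beta$ to $z_\alpha$, up to an error $O(\epsilon)$. Only boundedly many blocks in each row are non-zero. Transport around a triangle of bounded size is $1+O(\epsilon)$. Hence \eqref{eq:GJG} gives $\|G_AJG_A-G_A\|\le C\epsilon$. Pairing with a unit eigenvector, we see that each eigenvalue $\mu$ satisfies $|\mu|\le C_1\mu^2+C\epsilon$, where $C_1$ is a bound for $\|J\|$. For $G$ the same holds with $\epsilon=0$. Take $\lambda=1/(4C_1)$.
\end{proof}

Let $\Pi_A$ be the spectral projection of $G_A$ for eigenvalues greater than $2\lambda$. It depends smoothly on $A$, so its rank is locally constant. Let $\cU$ be the Banach manifold of pairs $(A,\xi)$ with
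\[\sup_\cV|F_A|<\epsilon,\qquad \operatorname{rank}\Pi_A=3b^+,\qquad \Pi_A\xi=\xi,\qquad \max_\alpha|\xi_\alpha|<\epsilon.\]
We study the gauge invariant equation
\begin{equation}\label{eq:main}
F_A^+=\Omega_A(\xi)^+.
\end{equation}
Its linearization differs from the anti-self-duality operator by a compact term and $3b^+$ extra variables. So modulo gauge it is Fredholm, of index
\begin{equation}\label{eq:index}
-2p_1(E)-3(1+b^+)+3b^+=1.
\end{equation}

There is a candidate for a reducible solution. Let $H^+$ be the sum of the positive eigenspaces of $G$, and consider
\begin{equation}\label{eq:abelian}
\Omega^1(Z)\oplus H^+\to\Omega^+(Z),\qquad (a,t)\mapsto d^+a-\sum t_\alpha\omega_\alpha^+.
\end{equation}
If $(a,t)$ is in the kernel, then $da-\sum t_\alpha\omega_\alpha$ is anti-self-dual and has square $\langle Gt,t\rangle\ge0$. This forces $t=0$ and $da=0$. Since $d^+$ has cokernel of dimension $b^+$, the map \eqref{eq:abelian} is onto. As $H^1(Z)=0$, there are therefore a unique $t\in H^+$ and a unique connection $A_0$ on $L$, up to gauge, with $F_{A_0}^+=u\sum t_\alpha\omega_\alpha^+$. We call $(A_0,tu)$ the \emph{abelian solution}.

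\begin{proposition}\label{prop:estimate}
If $\epsilon$ is small enough, the following hold for all sufficiently large $R$.
\begin{enumerate}[label=(\alph*)]
\item Every solution of \eqref{eq:main} in $\cU$ satisfies
\[\sup_\cV|F_A|\le\epsilon/2,\qquad\max_\alpha|\xi_\alpha|\le\epsilon/2,\qquad\|F_A\|^2_{L^2(Z\setminus\cV)}\le1/2.\]
\item The abelian solution lies in $\cU$.
\end{enumerate}
\end{proposition}

This is proved in Section~\ref{sec:estimate}.

\section{Proof of the main theorems}

\subsection{Proof of Theorem~\ref{thm:general}}
Fix $\epsilon$ and $R$ as in Proposition~\ref{prop:estimate}. Let $\mathcal M$ be the space of gauge equivalence classes of solutions in $\cU$.

\begin{lemma}\label{lem:compact}
The space $\mathcal M$ is compact.
\end{lemma}

\begin{proof}
Suppose a sequence of solutions has unbounded curvature. The maxima occur outside $\cV$, and near those points the connections are anti-self-dual. Rescaling there gives a non-flat instanton on $\R^4$. The curvature is bounded on $\cV$, so Proposition~\ref{prop:estimate}(a) bounds the energy of this instanton by $1/2$. But its energy is a positive integer, a contradiction.

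So $F_A$ is bounded, as are $\xi$ and $\nabla_AF_A^+$. In local Coulomb gauges the connections are then bounded in $W^{2,p}$ for every $p$. After gauge transformations, a subsequence converges in $C^1$. The right sides of \eqref{eq:main} then converge in $C^1$, and ellipticity gives convergence in $W^{2,6}$. By Proposition~\ref{prop:estimate}(a), the limit lies in $\cU$.
\end{proof}

\begin{lemma}\label{lem:reducible}
If $\epsilon$ is small, the abelian solution is the only point of $\mathcal M$ with non-trivial stabilizer. Its stabilizer is $S^1$.
\end{lemma}

\begin{proof}
Since $Z$ is simply connected and $p_1(E)\ne0$, a connection with non-trivial stabilizer has holonomy $SO(2)$ and stabilizer $S^1$. It preserves a splitting $E=\R\oplus L'$. The class $e'$ dual to $c_1(L')$ has square $-2$ and is congruent to $e$ mod $2$.

Each integer $e'\cdot y_\alpha$ is a fixed multiple of the integral of the curvature against $\omega_\alpha$. It is therefore $O(\epsilon)$, and so vanishes. Thus $e'\in\Lambda_0$. The vectors $(e\pm e')/2\in\Lambda_0$ sum to $e$, and their squares sum to $-2$. Since $e$ is essential, one of them is zero, and $e'=\pm e$.

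If the pair $(A,\xi)$ has non-trivial stabilizer, then $\xi$ lies in the trivial summand. The operators $S_A^\alpha$ reproduce parallel sections, so $G_A$ equals $G$ on that summand. Hence $(A,\xi)$ is the abelian solution.
\end{proof}

We finish as in \cite{FS}. Take a slice at the abelian solution. The stabilizer acts on it with weights zero and one. On the weight zero part, the linearized equation is \eqref{eq:abelian} restricted to coclosed forms, which is an isomorphism. By \eqref{eq:index}, the weight one part is a complex linear Fredholm operator of complex index one.

Add to the equation a small finite rank complex linear map, cut off near the origin of the slice, which makes this operator surjective. Nearby, the zero set is then equivariantly a disk in $\mathbb C$, and its quotient is a half-open interval. No new fixed points appear, because the perturbation vanishes on the fixed locus.

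The rest of the zero set lies where the gauge group acts freely. Cover it by finitely many slices, and add small finite rank perturbations to make it transverse, as in \cite[\S II.3]{Don}. Fredholm maps are locally proper, so Lemma~\ref{lem:compact} implies that the zero set stays compact. It is now a compact one-manifold with exactly one boundary point. This contradiction proves Theorem~\ref{thm:general}. \qed

\subsection{Proof of Theorem~\ref{thm:hyp}}
Reversing orientations if necessary, assume that $N$ is negative definite. Take $X=Z_+=M$, with a geodesic triangulation. Since $\widetilde M$ is contractible, a closed smooth manifold $Z_-$ homotopy equivalent to $M\#N$ has universal form $H_2(N)$. It also has a degree one map to $M$ which is an isomorphism on $\pi_1$. This contradicts Theorem~\ref{thm:general}. \qed

\subsection{Proof of Theorem~\ref{thm:main}}
Let $\Sigma$ be the Poincar\'e sphere, oriented as the boundary of the positive definite $E_8$ plumbing. Proposition~\ref{prop:example} below provides a hyperbolic homology manifold $X$ of small entropy with exactly two singular vertices, each with oriented link $\Sigma$.

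Replace the two cones by Freedman's contractible manifold with boundary $\Sigma$ \cite{Fre}. The result is a closed topological manifold $M$ homotopy equivalent to $X$. So it is aspherical, with word hyperbolic fundamental group. Its Kirby--Siebenmann invariant is twice the Rokhlin invariant of $\Sigma$, hence zero.

Suppose a finite index subgroup of $\pi_1(X)$ is the fundamental group of a closed aspherical smooth four-manifold $Z_-$. Then $Z_-$ is homotopy equivalent to a finite cover $X'$ of $X$, and we orient it so that the equivalence has degree one. Its universal form is zero. The space $X'$ has small entropy, and it has a positive resolution using $E_8$ plumbings and balls. This contradicts Theorem~\ref{thm:general}.

Finally, by the Poincar\'e conjecture a triangulated four-manifold is PL, and hence smoothable. \qed

\section{The energy estimate}\label{sec:estimate}

We now prove Proposition~\ref{prop:estimate}. Let $(A,\xi)$ be either a solution in $\cU$ or the abelian solution. Write $F=F_A$ and $\Omega=\Omega_A(\xi)$. In the abelian case $\xi=tu$ and $\Omega=u\sum t_\alpha\omega_\alpha$, and we read $G_A$ and $\Pi_A$ as $G$ and the projection onto $H^+$. In both cases $F^+=\Omega^+$, and
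\begin{equation}\label{eq:source}
|\Omega(y)|+|\nabla_A\Omega(y)|\le C\sum_{y\in\supp\omega_\alpha}|\xi_\alpha|.
\end{equation}
Constants are independent of the solution, as well as of $R$.

\subsection{Positivity of energy}
For a measurable function $\chi:Z\to[0,1]$, let $\osc\chi$ be its largest oscillation on any $V'_\alpha$. Let $\chi$ act on $\Xi$ by the scalars $\chi_\alpha=\chi(z_\alpha)$. Norms of forms are $L^2$ norms.

\begin{lemma}\label{lem:positive}
If $\epsilon$ is small, then
\[\int_Z\chi^2q(A)\ge c\big(\|\chi F\|^2+|\chi\xi|^2\big)-C\osc\chi\,\big(\|F\|^2+|\xi|^2\big).\]
\end{lemma}

\begin{proof}
Write $\Err$ for any quantity bounded in absolute value by $C\osc\chi\,(\|F\|^2+|\xi|^2)$. Since $F-\Omega$ is anti-self-dual,
\begin{equation}\label{eq:square}
q(A)=|F-\Omega|^2\mathrm{vol}+\langle\Omega\wedge\Omega\rangle-2\langle F\wedge\Omega\rangle.
\end{equation}
For the first term, \eqref{eq:source} gives
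\[\|\chi F\|^2\le2\|\chi(F-\Omega)\|^2+C|\chi\xi|^2+\Err.\]

For the second term, note that $\|[G_A,\chi]\|\le C\osc\chi$. By Lemma~\ref{lem:gap}, the projection $\Pi_A$ is a contour integral of the resolvent of $G_A$ at a definite distance from the spectrum. So $\|[\Pi_A,\chi]\|\le C\osc\chi$ as well. Since $\Pi_A\xi=\xi$, we obtain
\[\int\chi^2\langle\Omega\wedge\Omega\rangle=\langle G_A\chi\xi,\chi\xi\rangle+\Err\ge3\lambda|\chi\xi|^2+\Err.\]

For the third term,
\[\int\chi^2\langle F\wedge\Omega\rangle=\sum_\alpha\chi_\alpha^2I_\alpha+\Err,\qquad I_\alpha=\int\langle F,S^\alpha_A\xi_\alpha\rangle\wedge\omega_\alpha.\]
In the abelian case $I_\alpha$ is a multiple of $e\cdot y_\alpha=0$. Otherwise, put $\delta_\alpha=\sup_{V_\alpha}|F|<\epsilon$. In the trivialization of Lemma~\ref{lem:spread}, we have $F=da+a\wedge a$ with $|a|\le C\delta_\alpha$, and $|d(S_A^\alpha\xi_\alpha)|\le C\delta_\alpha|\xi_\alpha|$. Since $\omega_\alpha$ is closed, integration by parts gives
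\[|I_\alpha|\le C\delta_\alpha^2|\xi_\alpha|\le C\epsilon\,\delta_\alpha^2.\]
(The first inequality may be checked for smooth $A$ and extended by continuity.) By Lemma~\ref{lem:reg} and \eqref{eq:source},
\[\sum\chi_\alpha^2\delta_\alpha^2\le C\big(\|\chi F\|^2+|\chi\xi|^2\big)+\Err.\]
For small $\epsilon$, the third term of \eqref{eq:square} is thus absorbed by the first two.
\end{proof}

Taking $\chi=1$ gives
\begin{equation}\label{eq:total}
\|F\|^2+|\xi|^2\le C.
\end{equation}
Taking $\chi$ to be the indicator function of $\cV$ gives $\int_\cV q(A)\ge0$. The connection is anti-self-dual outside $\cV$, so the last inequality of Proposition~\ref{prop:estimate}(a) follows.

\subsection{Comparing the two halves}
Outside the core, $E$ is trivial and we regard $A$ as an $SU(2)$-connection. Pull it back by $c_\pm$ to obtain connections $A_\pm$ on $D$, defined away from a set of bounded size near $o$. Identifying $SU(2)$ with the unit quaternions, give the trivial bundle with fiber $\mathbb H$ the metric connection
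\[\nabla\Phi=d\Phi+A_-\Phi-\Phi A_+.\]
A unit section $\Phi$ is an isomorphism between the two bundles, and $|\nabla\Phi|$ measures the difference of the connections under this isomorphism. The connections $A_\pm$ restrict to the same connection on $\partial D$, so the section $1$ is parallel along $\partial D$.

Let $\mathcal G_R$ be the full subgraph of $\mathcal G$ on the four-simplices meeting $B_R$. Let $z_\sigma\in D$ be the center of the zero-handle of $\sigma$. For $\sigma,\tau$ within distance $3T$, choose a path of bounded length from $z_\tau$ to $z_\sigma$, and let $P_{\sigma\tau}$ be parallel transport along it. If $\Phi_\sigma$ is a vector at each $z_\sigma$, we write $|d\Phi(\sigma\tau)|=|\Phi_\sigma-P_{\sigma\tau}\Phi_\tau|$.

Fix a constant $\rho_1$ large enough to cover all the paths and disks used below, and then a much larger constant $r_0$. Let $\delta_\sigma$ be the minimum of $1$ and the supremum of $|F_{A_+}|+|F_{A_-}|$ over points located within $\rho_1$ of $\sigma$. When $r(\sigma)<r_0$, put $\delta_\sigma=1$ instead. Lemma~\ref{lem:reg}, \eqref{eq:source} and \eqref{eq:total} give
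\begin{equation}\label{eq:delta}
\sum_\sigma\delta_\sigma^2\le C.
\end{equation}
The holonomy around any of the loops used near $\sigma$ differs from the identity by at most $C\delta_\sigma$. This follows from Lemma~\ref{lem:trunc}(a) if $\delta_\sigma<1$, and is trivial otherwise.

Call $\sigma$ \emph{outer} if $r(\sigma)>R-T-2c_0$, \emph{inner} if $r(\sigma)<r_0$, and \emph{intermediate} otherwise. For outer $\sigma$, let $\Phi_\sigma$ be the parallel transport of $1$ from a point of $\partial D$, along a path of bounded length. For inner $\sigma$, put $\Phi_\sigma=0$. For intermediate $\sigma$, put
\[\Phi_\sigma=\operatorname{pr}\Big(\sum_\tau m_{\sigma\tau}P_{\sigma\tau}\Phi_\tau\Big),\]
where $\operatorname{pr}$ is the nearest point projection to the unit ball. By Lemma~\ref{lem:average}(a), the sum involves only vertices of $\mathcal G_R$ farther from $o$ than $\sigma$. So this defines $\Phi$ recursively, and $|\Phi_\sigma|\le1$.

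\begin{lemma}\label{lem:higgs}
We have $\sum_\eta|d\Phi(\eta)|^2+\sum_\sigma(1-|\Phi_\sigma|)^2\le C$.
\end{lemma}

\begin{proof}
There are boundedly many edges with an inner endpoint, and each contributes a bounded amount.

Suppose $\sigma$ and $\tau$ are outer and within distance $3T$. By Lemma~\ref{lem:trunc}(b), their chosen boundary points are joined by a path of bounded length in $\partial D$, along which $1$ is parallel. Hence
\begin{equation}\label{eq:outer}
|\Phi_\sigma-P_{\sigma\tau}\Phi_\tau|\le C\delta_\sigma.
\end{equation}
If an intermediate vertex $\sigma$ is adjacent to an outer one, then every vertex in the sum defining $\Phi_\sigma$ is outer. The weights sum to one and $\operatorname{pr}$ is $1$-Lipschitz, so \eqref{eq:outer} holds for this edge too.

Finally, suppose both ends of $\eta=\sigma\sigma'$ are intermediate. Apply Lemma~\ref{lem:average}(b) to $g(\tau)=P_{\sigma\tau}\Phi_\tau$. On $\Sh(\eta)$, the quantities $|dg|$ and $|d\Phi|$ differ by at most $C\delta_\sigma$. Also, $P_{\sigma\sigma'}P_{\sigma'\tau}$ differs from $P_{\sigma\tau}$ by at most $C\delta_\sigma$. Therefore
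\[|d\Phi(\eta)|\le\Big(\theta\sum_{\eta'\in\Sh(\eta)}|d\Phi(\eta')|^2\Big)^{1/2}+C\delta_\sigma.\]
Take $\ell^2$ norms over all edges. Lemma~\ref{lem:average}(c) and \eqref{eq:delta} give
\[\|d\Phi\|_{\ell^2}\le\tfrac12\|d\Phi\|_{\ell^2}+C,\]
which bounds the first sum.

The function $1-|\Phi_\sigma|$ vanishes at outer vertices, and we extend it by zero to $\mathcal G$. Its differences are bounded by $|d\Phi|$. So \eqref{eq:nonamenable} bounds the second sum.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:estimate}}
Fix an index $\alpha_0$. On each of $Z$ and $D$, choose a smooth function $s$ with bounded gradient which is within a bounded error of the distance from the location of a point to that of $z_{\alpha_0}$. The set $\{s\le R/2\}$ is far from the core. Below, $o(1)$ denotes a quantity tending to zero as $R\to\infty$, uniformly in $\alpha_0$ and in the solution.

The interval $[R/4,R/2]$ contains about $\sqrt R/4$ disjoint intervals of length $\sqrt R$. By \eqref{eq:delta} and Lemma~\ref{lem:higgs}, one of them, $\mathcal I$, satisfies
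\begin{equation}\label{eq:collar}
\sum_{s(z_\sigma)\in\mathcal I}\Big(\delta_\sigma^2+(1-|\Phi_\sigma|)^2+\sum_{\eta\ni\sigma}|d\Phi(\eta)|^2\Big)=o(1).
\end{equation}
Let $\mathcal I'$ be the middle third of $\mathcal I$. Choose a function $\vartheta(s)$ on $Z$ which increases linearly from $0$ to $\pi/2$ across $\mathcal I'$ and is constant on either side. Put $\chi=\cos\vartheta$ and $\chi'=\sin\vartheta$. Then $\osc\chi$ and $\osc\chi'$ are $o(1)$.

\begin{lemma}\label{lem:integer}
The number $\int_Z\chi^2q(A)$ is within $o(1)$ of an integer.
\end{lemma}

\begin{proof}
Work on $s^{-1}(\mathcal I')\subset D$. Extend each nearby $\Phi_\sigma$ to a ball about $z_\sigma$ using Lemma~\ref{lem:spread}. Extend the section $1$ over a collar of $\partial D$ by parallel transport in the normal direction. Let $\epsilon_\sigma$ be the sum of the $\delta_\tau$ and $|d\Phi(\eta)|$ within a sufficiently large bounded distance of $\sigma$.

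Near $z_\sigma$, these local sections have covariant derivative $O(\epsilon_\sigma)$ and differ from one another by $O(\epsilon_\sigma)$. For the collar section this uses Lemma~\ref{lem:trunc}(b), as in \eqref{eq:outer}. By \eqref{eq:collar}, they all have length $1+o(1)$, and $\sum\epsilon_\sigma^2=o(1)$ over our region.

Combine them with a partition of unity, using only the collar section near $\partial D$, and normalize. This gives an isomorphism of the two $SU(2)$-bundles which is the identity along $\partial D$. Under it, $b=A_--A_+$ satisfies $|b|\le C\epsilon_\sigma$ near $z_\sigma$, and $b$ restricts to zero on $\partial D$.

For almost every $s_0\in\mathcal I'$, the set $O=\{s\le s_0\}\subset D$ is a manifold with corners. The two bundles are identified over all of $\partial O$, so the Chern--Weil formula gives
\[\int_O\big(q(A_-)-q(A_+)\big)\equiv\int_{\{s=s_0\}}\operatorname{cs}(A_+,A_-)\pmod{\mathbb Z}.\]
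Here $\operatorname{cs}$ is the relative Chern--Simons form. It vanishes on $\partial D$ and satisfies
\[|\operatorname{cs}(A_+,A_-)|\le C\big(|b|(|F_{A_+}|+|F_{A_-}|)+|b|^3\big).\]
Thus the integral of $|\operatorname{cs}|$ over $s^{-1}(\mathcal I')$ is at most $C\sum\epsilon_\sigma^2=o(1)$. By the coarea formula, we can choose $s_0$ so that its integral over $\{s=s_0\}$ is $o(1)$.

Since the maps $c_\pm$ have degree one,
\[\int_Z\chi^2q(A)=\int_D(\chi\circ c_-)^2q(A_-)-\int_D(\chi\circ c_+)^2q(A_+).\]
Both weights agree with the indicator function of $O$ outside a bounded neighborhood of $s^{-1}(\mathcal I')$. By \eqref{eq:collar}, that neighborhood contributes $o(1)$. The lemma follows.
\end{proof}

By Lemma~\ref{lem:positive} and \eqref{eq:total}, both $\int\chi^2q(A)$ and $\int(\chi')^2q(A)$ are at least $-o(1)$. Their sum is $1/2$. So the integer in Lemma~\ref{lem:integer} is zero. Applying Lemma~\ref{lem:positive} once more gives
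\[\|\chi F\|^2+|\chi\xi|^2=o(1).\]
Now $\chi=1$ on $\{s\le R/4\}$. By Lemma~\ref{lem:reg} and \eqref{eq:source}, both $\sup_{V'_{\alpha_0}}|F|$ and $|\xi_{\alpha_0}|$ are $o(1)$. As $\alpha_0$ was arbitrary, this proves part (a), and it proves the same bounds for the abelian solution.

For part (b), it remains to compute the rank of $\Pi_{A_0}$. Outside the core, write the connection on $L$ as $d+ia$. The connections $d+i\mu a$, for $0\le\mu\le1$, all have curvature less than $\epsilon$ on $\cV$. By Lemma~\ref{lem:gap}, the rank is constant along this path. At $\mu=0$ the operator is $G\otimes1_{\R^3}$, so the rank is $3b^+$. \qed

\section{Hyperbolization with small entropy}

It remains to construct the space used for Theorem~\ref{thm:main}. The construction is that of Davis--Januszkiewicz, in the strict form of Charney--Davis, with the wide pieces of Ontaneda.

\begin{proposition}\label{prop:example}
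There is a hyperbolic homology manifold of small entropy with exactly two singular vertices, each with oriented link $\Sigma$.
\end{proposition}

\begin{proof}
Cone off the boundary of the negative definite $E_8$ plumbing, and take the oriented connected sum of two copies. This polyhedron has two singular points, each with link $\Sigma$. Gromov's hyperbolization \cite[\S4c]{DJ} turns it into an oriented, non-positively curved cube complex $\mathcal C$ with the same two singular points. Let $m$ be the largest number of four-cubes at a vertex of $\mathcal C$.

Charney and Davis \cite[\S\S6--7]{CD} construct a compact oriented hyperbolic four-manifold with right-angled corners which has the face structure and symmetries of the four-cube, with one vertex for each vertex of the cube. Substituting this piece for each cube of $\mathcal C$ gives a piecewise hyperbolic, locally CAT$(-1)$ complex $X$ with the same oriented links. Ontaneda \cite[Proposition 2.1]{Ont} shows that, for any $w$, the piece can be chosen so that all its faces have embedded normal neighborhoods of width greater than $w$. We claim that $X$ has small entropy when $w$ is large.

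The space $\wX$ is a union of convex chambers. Each is a right-angled polyhedron in $\mathbb H^4$ whose disjoint faces are more than $w$ apart. Each face lies in at most $m$ chambers. Let $\rho$ be large, and put $\rho_k=10^k\rho$ and $w=10^7\rho$.

We first show that any ball $B(x,\rho)$ is covered by $m$ chambers. Let $\Delta$ be a chamber containing $x$. Its facets within $w/2$ of $x$ meet pairwise, so there are at most four of them. Choose $k\in\{1,\dots,5\}$ so that no facet of $\Delta$ has distance from $x$ in $(\rho_k,\rho_{k+1}]$. Let $\mathsf f$ be the intersection of the facets within $\rho_k$ of $x$, or $\Delta$ if there are none. Projecting successively to these mutually orthogonal facets gives $\bar x\in\mathsf f$ with $d(x,\bar x)\le4\rho_k$.

Suppose $B(\bar x,5\rho_k)$ leaves the union of the chambers containing $\mathsf f$. Then it meets a facet $\mathsf g\not\supset\mathsf f$ of one of those chambers. Since $5\rho_k<w$, this facet meets $\mathsf f$, and by orthogonality $d(\bar x,\mathsf f\cap\mathsf g)\le5\rho_k$. The face $\mathsf f\cap\mathsf g$ lies in a facet of $\Delta$ not containing $\mathsf f$. That facet is within $9\rho_k$ of $x$, contrary to the choice of $k$. So $B(x,\rho)$ is covered by the chambers containing $\mathsf f$.

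Nearest point projection to a chamber is $1$-Lipschitz. Hence $B(x,\rho)$ meets each chamber in a subset of a hyperbolic ball of radius $\rho$, and has volume at most $Cme^{3\rho}$ for a universal constant $C$. Balls of radius $1/2$ have volume bounded below by a universal constant, since at most four facets are nearby.

A maximal $1$-separated subset of $\wX$ therefore has at most $n=C'me^{3\rho}$ points in any ball of radius $\rho-1$, where $C'$ is universal. Subdividing geodesics, we see that it has at most $n^j$ points within $j(\rho-3)$ of any one of its points. So the volume of balls grows with exponent at most
\[\frac{3\rho+\log(C'm)}{\rho-3}.\]
Since $m$ does not depend on $\rho$, this is less than $4$ for large $\rho$.
\end{proof}

\end{document}
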